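\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{C^\infty_c}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[On local solvability]{On the local solvability of wave equations with arbitrary degeneracy and change of type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
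We prove that the equations $u_{tt}-(a(t,x)u_x)_x=f$ and $u_{tt}-a(t,x)u_{xx}=f$ are locally solvable for every real smooth coefficient $a$, whatever its zeros, oscillations and changes of sign. The same holds for every formally self-adjoint second order operator in the plane with real smooth coefficients and non-vanishing principal part. We characterise the first order terms which preserve solvability for all $a$ by a condition of Nirenberg--Treves type. Examples with $a\ge0$ show that our Sobolev exponents are optimal, that three $x$-derivatives of $a$ are the regularity threshold, and that the result fails in every space dimension $n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the existence of solutions, near the origin, of the equation
\begin{equation}\label{eq_div}
\partial_t^2u-\partial_x(a(t,x)\partial_xu)=f(t,x),\qquad (t,x)\in\R^2,
\end{equation}
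and of its non-divergence counterpart
\begin{equation}\label{eq_nondiv}
\partial_t^2u-a(t,x)\partial_x^2u=f(t,x),
\end{equation}
where $a$ is real valued. Nothing is assumed on the sign of $a$ or on the way it vanishes. The equations may therefore be weakly hyperbolic, degenerate elliptic or of mixed type, as happens in transonic flow and in the bending of surfaces. We call an operator $P$ \emph{locally solvable} at the origin if for every smooth $f$ the equation $Pu=f$ has a distribution solution in some neighbourhood of the origin.

For operators of principal type, local solvability is governed by the condition $(\Psi)$ of Nirenberg and Treves \cite{NT70,BF73,Le88,D06}. This theory says nothing at the points where $a$ vanishes together with its gradient, since the characteristics are double there. Reality and self-adjointness are not sufficient in general: H\"ormander \cite[Chapter VI]{H63} exhibited an unsolvable, formally self-adjoint second order operator with real coefficients in $\R^3$. Let us review what is known in two variables.

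When $a\ge0$ one can try to solve a Cauchy problem. This works under Oleinik's condition \cite{O70}, in particular when $a$ depends only on $x$ (see also \cite{G21}). It also works for analytic $a$, by a theorem of Nishitani \cite{N80}, and under finite order conditions \cite{CNOP11}. However, Colombini and Spagnolo \cite{CS82} found a smooth $a(t)\ge0$ for which the Cauchy problem is ill-posed. In \cite{CS89} they showed that oscillating coefficients can also prevent the existence of local solutions; for instance, \eqref{eq_div} with a H\"older continuous coefficient may have no $C^1$ solution. Egorov \cite{E96} constructed a weakly hyperbolic equation with smooth coefficients and a first order term which has no distribution solution.

When $a$ changes sign, the usual tool is the multiplier method of Friedrichs and Morawetz \cite{F58,M58}. The known existence theorems require geometric conditions on the zero set of the coefficient or differential inequalities, see \cite{Li86,HK10,Kh11}. A parallel line of research starts from Kannai's unsolvable operator \cite{Ka71} and includes \cite{BF76,CCP10}. Its most general results are due to Federico and Parmeggiani \cite{FP16,FP18}. They require either that the sign-changing coefficient have simple zeros, or that the operator contain a non-vanishing first order term of Schr\"odinger type. Dencker's theorem on operators of subprincipal type \cite{D24} needs a term of the latter kind as well, and an operator with real coefficients has none. To the best of our knowledge,
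\begin{itemize}
\item it has remained open whether \eqref{eq_div} and \eqref{eq_nondiv} are locally solvable for every real smooth $a$, even when $a\ge0$, and whether H\"ormander's example has an analogue in the plane with non-vanishing principal part.
\end{itemize}

We answer both questions. Our {\bf main result} consists of the following statements.
\begin{itemize}
\item[(A)] \emph{If $a$ is real and $\partial_x^ja\in L^\infty$ for $j\le3$, then near the origin \eqref{eq_div} has a solution $u\in H^{-1/2}$ for every $f\in H^{1/2}$, and \eqref{eq_nondiv} has a solution $u\in H^{1/2}$ for every $f\in H^{3/2}$.}
\item[(B)] \emph{Every formally self-adjoint second order operator in the plane with real smooth coefficients is locally solvable at each point where its principal part does not vanish.}
\item[(C)] \emph{Let $b,c,d$ be real and smooth. The operator
\begin{equation}\label{op_P}
Pu=\partial_t^2u-\partial_x(a\,\partial_xu)+b\,\partial_xu+d\,\partial_tu+cu
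\end{equation}
is locally solvable at the origin for every real smooth $a$ if and only if, near the origin, $b$ does not change sign from $-$ to $+$ as $x$ increases (Definition \ref{def_Psi}).}
\item[(D)] \emph{Statement {\rm(A)} is sharp already for $a\ge0$. Neither Sobolev exponent for \eqref{eq_div} can be improved. Local solvability may fail if $a$ is only in $C^{2,\gamma}$ for all $\gamma<1$. It may also fail for smooth $a$ in every space dimension $n\ge2$.}
\end{itemize}

The existence proofs use an energy estimate with a nonlocal multiplier, which is essentially $x$ times the Hilbert transform in $x$. They rely on the fact that a frequency in one dimension has only two directions, as does Lerner's two-dimensional theorem \cite{Le88}. As in the energy estimates of \cite[Section 3]{G21} for $a=a(x)\ge0$, the terms containing $\partial_xa$ cancel at one particular Sobolev order, the energy controls only a time derivative, and the unknown is recovered by integrating in $t$. The examples in (D) use the oscillating coefficients of \cite{CDS79,CJS87,CS89}.

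Section \ref{sec_prelim} collects criteria for solvability and non-solvability. In Section \ref{sec_model} we prove (A), where the argument reduces to an exact identity. Section \ref{sec_general} introduces lower order terms and proves (B) and the sufficiency in (C). The necessity in (C) is the subject of Section \ref{sec_nec}, and Section \ref{sec_ex} contains the three examples which give (D).

\section{Preliminaries}\label{sec_prelim}

\subsection{Function spaces and a criterion for solvability}
We write $(\cdot,\cdot)$ for the $L^2$ product and its extension by duality, and $P^*$ for the formal adjoint of $P$. Fix an odd non-decreasing function $h\in C^\infty(\R)$ with $h'(0)>0$ and $h(\xi)=1$ for $\xi\ge1$. Then $\lambda(\xi)=\xi/h(\xi)$ is smooth and positive, and equals $|\xi|$ for $|\xi|\ge1$. We set
\[
\Lambda=\lambda(D_x),\qquad \mathcal H=ih(D_x)=\partial_x\Lambda^{-1},\qquad D_x=-i\partial_x.
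\]
Note that $\mathcal H^*=-\mathcal H$. Let $H^{r,s}$ be the Hilbert space with norm
\[
\nm{u}_{r,s}=\nm{(1+D_t^2)^{r/2}\Lambda^su}_{L^2(\R^2)}.
\]
Its dual is $H^{-r,-s}$, and multiplication by a test function is bounded on it. A single index refers to the usual Sobolev spaces. We have $H^s(\R^2)\subset H^{-1,s}$ for $s\ge0$, and $H^{1,\pm1/2}\subset H^{\pm1/2}(\R^2)$.

\begin{proposition}\label{prop_dual}
Let $\sigma\in\R$ and $S=(-\delta,\delta)^2$, and assume that $P^*$ maps $\Cc(S)$ into $H^{-1,1/2-\sigma}$. Suppose that there are an operator $M$ and a constant $C$ such that, for all $v\in\Cc(S)$,
\begin{gather}
\nm{Mv}_{1,\sigma-1/2}\le C\nm{v}_{1,-\sigma-1/2},\label{M_bdd}\\
\Re(P^*v,Mv)\ge\tfrac12\nm{v_t}_{0,-\sigma-1/2}^2-C\nm{v}_{0,-\sigma-1/2}^2.\label{M_pos}
\end{gather}
Then there is $T>0$ such that, for every $f\in H^{-1,\sigma+1/2}$, some $u\in H^{1,\sigma-1/2}$ satisfies $Pu=f$ in $\Omega=(-T,T)\times(-\delta,\delta)$.
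\end{proposition}

\begin{proof}
For $v\in\Cc(\Omega)$, integration in $t$ gives $\nm{v}_{0,s}\le2T\nm{v_t}_{0,s}$ for every $s$. If $T\le\delta$ and $16CT^2\le1$, the last term of \eqref{M_pos} is absorbed, and \eqref{M_bdd} yields
\[
\nm{v}_{1,-\sigma-1/2}\le C'\nm{P^*v}_{-1,1/2-\sigma}.
\]
Hence $P^*v\mapsto(f,v)$ is a well defined, bounded antilinear functional on a subspace of $H^{-1,1/2-\sigma}$. By the Hahn--Banach theorem there is $u\in H^{1,\sigma-1/2}$ with $(u,P^*v)=(f,v)$ for all $v\in\Cc(\Omega)$.
\end{proof}

\subsection{A criterion for non-solvability}
The next statement is a version of H\"ormander's necessary inequality \cite[Chapter VI]{H63}. We say that a sequence of sets \emph{shrinks to the origin} if every neighbourhood of the origin contains all but finitely many of them.

\begin{proposition}\label{prop_non}
Let $P$ have smooth coefficients in $\R^m\setminus\{0\}$ and let $(r_k)$, $(s_k)$ be non-decreasing real sequences. Suppose that there are non-zero $v_k\in\Cc(\R^m\setminus\{0\})$, with supports shrinking to the origin, such that
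\begin{equation}\label{quasi}
\nm{P^*v_k}_{H^{r_k}}\le k^{-1}\nm{v_k}_{H^{-s_k}},\qquad k\ge1.
\end{equation}
Then there is $f\in\bigcap_jH^{s_j}$ such that, for every neighbourhood $\Omega$ of the origin, no $u\in\bigcup_jH^{-r_j}_{\rm loc}(\Omega)$ satisfies $Pu=f$ in $\Omega\setminus\{0\}$.
\end{proposition}

\begin{proof}
Put $e_k=k^{-1}\nm{v_k}_{H^{-s_k}}$. Suppose that the functionals $f\mapsto(f,v_k)/e_k$ are pointwise bounded on the Fr\'echet space $\bigcap_jH^{s_j}$. The Banach--Steinhaus theorem then gives $j$ and $C$ with $\nm{v_k}_{H^{-s_j}}\le Ce_k$ for all $k$. This is false for $k>\max(j,C)$. Hence $(f,v_k)/e_k$ is unbounded for some $f$.

Let $u\in H^{-r_j}_{\rm loc}(\Omega)$ be a solution, and let $\chi\in\Cc(\Omega)$ equal $1$ near the origin. For large $k$ we obtain $|(f,v_k)|=|(\chi u,P^*v_k)|\le\nm{\chi u}_{H^{-r_j}}e_k$, a contradiction.
\end{proof}

If $s_k\to\infty$ then $f$ is smooth. If $r_k\to\infty$ then all distribution solutions are excluded.

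\begin{remark}\label{rem_glue}
We shall apply this as follows. We take pairwise disjoint open sets $U_k\subset\R^m\setminus\{0\}$ shrinking to the origin. For each $k$ separately we construct $a_k,v_k\in\Cc(U_k)$ such that $\nm{a_k}_{C^k}\le2^{-k}$ and \eqref{quasi} holds for the operator with coefficient $a_k$. Then $a=\sum_ka_k$ is smooth and equals $a_k$ on $U_k$, so Proposition \ref{prop_non} applies to the operator with coefficient $a$.
\end{remark}

\begin{lemma}\label{lem_low}
Let $v\in\Cc(\R^m)$ depend on a parameter $L\ge1$ and be supported in a fixed compact set. If $\nm{v}_{C^j}\le C_jL^j$ for all $j$, and $\sup|v|$ is bounded away from zero, then
\[
\nm{v}_{L^2}^2\ge C^{-1}L^{-m},\qquad \nm{v}_{H^{-k}}\ge (C'_k)^{-1}L^{-m-k}.
\]
\end{lemma}

\begin{proof}
By the gradient bound, $|v|$ is bounded away from zero on a ball of radius comparable to $1/L$. This gives the first inequality. The second follows from $\nm{v}_{L^2}^2\le\nm{v}_{H^k}\nm{v}_{H^{-k}}$.
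\end{proof}

\subsection{Weyl calculus}
We use pseudo-differential operators in $x$ only, with symbols in $S^\mu=S^\mu_{1,0}(\R\times\R)$ uniformly in the parameter $t$. The following facts are contained in \cite[Sections 18.1 and 18.5]{H85}. If $p\in S^\mu$, its Weyl quantisation $p^w$ maps $H^{s}$ to $H^{s-\mu}$ and has adjoint $\bar p^{\,w}$. Moreover, $p^wq^w=(p\#q)^w$. For real $p\in S^\mu$ and $q\in S^\nu$, the terms in the expansion of $p\#q$ are alternately real and imaginary, so that
\begin{equation}\label{weyl}
\Re(p\#q)-pq\in S^{\mu+\nu-2},\qquad
\Im(p\#q)+\tfrac12\{p,q\}\in S^{\mu+\nu-3}.
\end{equation}
Here $\{p,q\}=p_\xi q_x-p_xq_\xi$.

Let $g(t,x)$ be real and bounded together with all its derivatives. The Weyl symbol of $\Lambda^rg\Lambda^r$ is real, and the two Poisson brackets in its expansion cancel. Hence
\begin{equation}\label{sandwich}
\lambda^r\#g\#\lambda^r-g\lambda^{2r}\in S^{2r-2}.
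\end{equation}

\section{The case without lower order terms}\label{sec_model}
In this section $P_0=\partial_t^2-\partial_xa\partial_x$, and we assume only that
\begin{itemize}
\item[(H1)] $a$ is real and $\partial_x^ja\in L^\infty$ near the origin for $j=0,1,2,3$.
\end{itemize}
After a cut-off we may suppose that $a$ has compact support and that these bounds hold on $\R^2$. By interpolation and duality, multiplication by $a$ is bounded on $H^{0,s}$ for $|s|\le3$. This gives a meaning to all the products below.

\subsection{The energy identity}
Consider the multiplier
\[
M=x\mathcal H-\Lambda^{-1}.
\]
Since $\partial_x\Lambda^{-1}=\mathcal H$, we have $\partial_xM=x\mathcal H\partial_x$. Furthermore, $[x,\mathcal H]=-h'(D_x)$. For $v\in\Cc(\R^2)$, integration by parts therefore gives
\begin{align*}
\Re(v_{tt},Mv)&=\nm{v_t}_{0,-1/2}^2-\tfrac12([x,\mathcal H]v_t,v_t),\\
\Re(-\partial_x(av_x),Mv)&=\Re(av_x,x\mathcal Hv_x).
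\end{align*}
Adding the two formulas we obtain
\begin{equation}\label{identity}
\Re(P_0v,Mv)=\nm{v_t}_{0,-1/2}^2+\tfrac12(h'(D_x)v_t,v_t)+\Re(xa\,v_x,\mathcal Hv_x).
\end{equation}
The second term on the right is non-negative. The coefficient $a$ appears only in the third term, which is a commutator with $\mathcal H$.

\subsection{Estimate of the commutator}
The following bound is of the kind familiar for Hankel forms.

\begin{proposition}\label{prop_hankel}
If $g\in W^{3,\infty}(\R)$ is real and $w\in\Cc(\R)$, then
\[
|\Re(gw,\mathcal Hw)|\le C\nm{g}_{W^{3,\infty}}\nm{w}_{H^{-3/2}}^2.
\]
\end{proposition}

\begin{proof}
Write $w=w_0+w_++w_-$ by restricting $\widehat w$ to $|\xi|\le1$, $\xi>1$ and $\xi<-1$. Then $\mathcal Hw=\mathcal Hw_0+iw_+-iw_-$. The $H^{3/2}$ norms of $gw_0$ and $g\mathcal Hw_0$ are at most $C\nm{g}_{W^{3,\infty}}\nm{w}_{H^{-3/2}}$, which takes care of all terms containing $w_0$. Since $g$ is real, $\Re(gw_\pm,iw_\pm)=0$. It remains to estimate $(gw_+,w_-)$.

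For $j\ge0$ let $w_{\pm,j}$ be the part of $w_\pm$ with $2^j<|\xi|\le2^{j+1}$. The product $F=w_{+,j}\overline{w_{-,l}}$ is integrable and has spectrum in $[R,4R]$, where $R=2^{\max(j,l)}$. Choose a Schwartz function $K$ with $\widehat K(\xi)=(i\xi)^{-3}$ on $[1,4]$, and put $K_R(x)=R^{-2}K(Rx)$. Then $F=\partial_x^3(K_R*F)$ and $\nm{K_R}_{L^1}=CR^{-3}$. Integrating by parts three times, we get
\[
|(gw_{+,j},w_{-,l})|\le C\nm{g'''}_{L^\infty}\,2^{-\frac32|j-l|}
\bigl(2^{-\frac32j}\nm{w_{+,j}}_{L^2}\bigr)\bigl(2^{-\frac32l}\nm{w_{-,l}}_{L^2}\bigr).
\]
Summing over $j$ and $l$ by Schur's test completes the proof.
\end{proof}

\subsection{Existence result}

\begin{theorem}\label{theo_model}
Under {\rm(H1)} there is a neighbourhood $\Omega$ of the origin such that
\begin{itemize}
\item[(i)] for every $f\in H^{-1,1/2}$ some $u\in H^{1,-1/2}$ solves \eqref{eq_div} in $\Omega$;
\item[(ii)] for every $f\in H^{-1,3/2}$ some $u\in H^{1,1/2}$ solves \eqref{eq_nondiv} in $\Omega$.
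\end{itemize}
\end{theorem}

\begin{proof}
(i) We use Proposition \ref{prop_dual} with $\sigma=0$ on a small square. The formula $x\mathcal Hv=\mathcal H(xv)-h'(D_x)v$ gives \eqref{M_bdd}. Apply Proposition \ref{prop_hankel} with $g=xa(t,\cdot)$ and $w=v_x(t,\cdot)$, and integrate in $t$. This bounds the last term of \eqref{identity} in modulus by $C\nm{v}_{0,-1/2}^2$. Since $P_0^*=P_0$, we have \eqref{M_pos}.

(ii) By (i) there is $U\in H^{1,-1/2}$ with $P_0U=f_x$ in $\Omega=(-T,T)\times(-\delta,\delta)$. Let $\chi\in\Cc(\R_x)$ equal $1$ on $[-\delta,\delta]$, and let $u_1$ be $\chi$ times the primitive in $x$ of $\chi U$ which vanishes near $-\infty$. Then $u_1\in H^{1,1/2}$ and $\partial_xu_1=U$ in $\Omega$. Consequently,
\[
\partial_x(\partial_t^2u_1-a\partial_x^2u_1-f)=P_0U-f_x=0\quad\text{in }\Omega.
\]
The expression in brackets is thus a distribution $g(t)$. Pairing it with a test function in $x$ shows that $g\in H^{-1}(-T,T)$. Choose $G\in H^1(\R)$ with $G''=g$ on $(-T,T)$. Then $u=u_1-G(t)\chi(x)$ is the required solution.
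\end{proof}

\section{Local solvability with lower order terms}\label{sec_general}
We pass to the operator $P$ in \eqref{op_P}, with real smooth coefficients.

\begin{definition}\label{def_Psi}
A real function $b$ satisfies condition $(\Psi)$ if some neighbourhood of the origin contains no pair of points $(t_1,x_1)$, $(t_2,x_2)$ with
\begin{equation}\label{bad_pair}
x_1<x_2,\qquad b(t_1,x_1)<0<b(t_2,x_2).
\end{equation}
\end{definition}

For instance, $(\Psi)$ holds if $b\ge0$, if $b\le0$, or if $xb\le0$. Our hypothesis in this section is
\begin{itemize}
\item[(H2)] $b=b_0+\sigma a_x+\theta a$, where $\sigma\in\R$ is a constant, $b_0$ and $\theta$ are real smooth functions, and $b_0$ satisfies $(\Psi)$.
\end{itemize}
Equations \eqref{eq_div} and \eqref{eq_nondiv} correspond to $b_0=\theta=0$, with $\sigma=0$ and $\sigma=1$ respectively.

\subsection{Reductions and construction of the multiplier}
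Let $\psi\in\Cc(\R^2)$ be real, with $2\psi_t=d$ near the origin. Passing from $P$ to $e^\psi Pe^{-\psi}$ removes $d$ near the origin, replaces $\theta$ by $\theta+2\psi_x$, and changes $c$. Since $e^{\pm\psi}$ preserve the spaces $H^{r,s}$, we may assume that $d=0$.

Choose $\delta>0$ so small that the square $S_0=(-2\delta,2\delta)^2$ contains no pair \eqref{bad_pair} for $b_0$, and that $8\delta\sup_{S_0}|\theta|\le1$. Let $x_0$ be the infimum of the $x$-coordinates of the points of $S_0$ where $b_0<0$, and let $x_0=2\delta$ if there are none. Then
\[
(x-x_0)b_0\le0\quad\text{in }S_0.
\]
Multiply $a,b_0,\theta,c$ by a function in $\Cc(S_0)$ which takes values in $[0,1]$ and equals $1$ on $S=(-\delta,\delta)^2$. Then redefine $b$ by the formula in (H2). This does not change $P$ in $S$.

Take a real $\rho\in\Cc(\R)$ with $\rho(x)=x-x_0$ for $|x|\le2\delta$, and put $q=1-\rho\theta$. On the whole of $\R^2$ we now have
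\begin{equation}\label{signs}
\rho'a=a,\qquad -\rho b_0\ge0,\qquad q\ge\tfrac12.
\end{equation}
We define
\[
M=im_0^w-m_1^w,\qquad m_0=\rho(x)h(\xi)\lambda(\xi)^{-2\sigma},\qquad m_1^w=\Lambda^{-\sigma-1/2}q\,\Lambda^{-\sigma-1/2}.
\]
The symbols $m_0\in S^{-2\sigma}$ and $m_1\in S^{-2\sigma-1}$ are real. Both $M$ and $[\partial_t,M]$ have order at most $-2\sigma$ in $x$, so \eqref{M_bdd} holds.

\subsection{Energy estimate}

\begin{proposition}\label{prop_energy}
The inequality \eqref{M_pos} holds for all $v\in\Cc(S)$.
\end{proposition}

\begin{proof}
We have $P^*=\partial_t^2+l^w$, where
\[
l=l_2-il_1+l_0,\qquad l_2=a\xi^2,\quad l_1=b\xi,\quad l_0=\tfrac14a_{xx}-\tfrac12b_x+c.
\]
The three symbols $l_j\in S^j$ are real.

We first treat $\partial_t^2$. The operator $im_0^w$ is skew-adjoint and independent of $t$, so $\Re(v_{tt},im_0^wv)=0$. With $V=\Lambda^{-\sigma-1/2}v$ we obtain
\begin{equation}\label{t_part}
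\begin{split}
\Re(v_{tt},Mv)&=-\Re(V_{tt},qV)=(qV_t,V_t)-\tfrac12(q_{tt}V,V)\\
&\ge\tfrac12\nm{V_t}_{L^2}^2-C\nm{V}_{L^2}^2.
\end{split}
\end{equation}

Next, $\Re(l^wv,Mv)=(e^wv,v)$ with $e=\Re\bigl((-im_0-m_1)\#l\bigr)$. Explicitly,
\begin{align*}
e={}&\Im(m_0\#l_2)-\Re(m_0\#l_1)-\Re(m_1\#l_2)\\
&+\Im(m_0\#l_0)-\Im(m_1\#l_1)-\Re(m_1\#l_0).
\end{align*}
We compute modulo $S^{-2\sigma-1}$, and may therefore assume that $|\xi|\ge1$. By \eqref{weyl}, the three terms in the second line belong to $S^{-2\sigma-1}$. For those in the first line, \eqref{weyl} and \eqref{sandwich} give
\begin{align*}
\Im(m_0\#l_2)&\equiv-\tfrac12\{m_0,a\xi^2\}\equiv(\rho'a+\sigma\rho a_x)\lambda^{1-2\sigma},\\
\Re(m_0\#l_1)&\equiv\rho\,(b_0+\sigma a_x+\theta a)\lambda^{1-2\sigma},\\
\Re(m_1\#l_2)&\equiv(1-\rho\theta)a\,\lambda^{1-2\sigma}.
\end{align*}
Since $\rho'a=a$, all the terms containing $a$ or $a_x$ cancel. Using \eqref{sandwich} once more, we are left with
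\[
e\equiv-\rho b_0\lambda^{1-2\sigma}\equiv\lambda^{1/2-\sigma}\#(-\rho b_0)\#\lambda^{1/2-\sigma}.
\]
By \eqref{signs}, the last symbol defines a non-negative operator. A remainder in $S^{-2\sigma-1}$ contributes at most $C\nm{v}_{0,-\sigma-1/2}^2$. Hence $\Re(l^wv,Mv)\ge-C\nm{V}_{L^2}^2$, and we conclude by adding \eqref{t_part}.
\end{proof}

\subsection{Existence result}
Propositions \ref{prop_dual} and \ref{prop_energy} prove the following theorem.

\begin{theorem}\label{theo_main}
Let the operator \eqref{op_P} have real smooth coefficients satisfying {\rm(H2)}. Then there is a neighbourhood $\Omega$ of the origin such that, for every $f\in H^{-1,\sigma+1/2}$, some $u\in H^{1,\sigma-1/2}$ satisfies $Pu=f$ in $\Omega$.
\end{theorem}

The case $b=\theta a$ has a formulation which does not depend on the coordinates.

\begin{corollary}\label{cor_plane}
Let $A$ be a symmetric $2\times2$ matrix, $\omega$ a vector and $c$ a function, all real and smooth near $0\in\R^2$. Let $A(0)\ne0$ and
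\[
Lu=\operatorname{div}(A\nabla u)+A\omega\cdot\nabla u+cu.
\]
Then, in a fixed neighbourhood of the origin, $Lu=f$ has a solution $u\in H^{-1/2}$ for every $f\in H^{1/2}$.
\end{corollary}

\begin{proof}
Choose a linear function $t$ such that $g_1=A\nabla t\cdot\nabla t$ does not vanish at the origin. The vector field $A\nabla t$ is transversal to the line $t=0$. It therefore has a first integral $x$ such that $(t,x)$ are local coordinates centred at the origin.

Put $g_2=A\nabla x\cdot\nabla x$, and let $J$ be the density of Lebesgue measure in these coordinates. Since $A\nabla t\cdot\nabla x=0$, we have
\[
L=J^{-1}\bigl(\partial_tJg_1\partial_t+\partial_xJg_2\partial_x\bigr)+g_1\omega_1\partial_t+g_2\omega_2\partial_x+c,
\]
where $\omega=\omega_1\nabla t+\omega_2\nabla x$. Thus $g_1^{-1}L$ has the form \eqref{op_P}, with
\[
a=-g_2/g_1,\qquad b=-(\omega_2+\partial_x\log|Jg_1|)\,a.
\]
Theorem \ref{theo_main} applies with $\sigma=0$ and $b_0=0$.
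\end{proof}

The real formally self-adjoint operators of second order are exactly those with $\omega=0$, so (B) follows. The assumption $A(0)\neq0$ cannot be dropped. Indeed, $L=(x\partial_t-t\partial_x)^2$ is formally self-adjoint and annihilates all radial test functions, so $Lu=1$ has no solution near the origin.

\begin{example}
Let $z(y)$ be a smooth solution of the planar Monge--Amp\`ere equation $\det D^2z=K(y)F(y,z,\nabla z)$, with $K$ and $F$ real and smooth and $F\ne0$. The linearised operator at $z$ is
\[
Lu=\operatorname{div}(A\nabla u)-KF_p\cdot\nabla u-KF_zu,
\]
where $A$ is the cofactor matrix of $D^2z$. Since $A\,D^2z=KF\,I$, we have $-KF_p=A\omega$ with $\omega=-D^2z\,F_p/F$. Hence $L$ is locally solvable wherever $D^2z\neq0$, with no condition on the zeros of $K$.
\end{example}

\section{Necessity of condition \texorpdfstring{$(\Psi)$}{(Psi)}}\label{sec_nec}
Let $b,c,d$ be real and smooth, and suppose that $b$ violates $(\Psi)$. We construct a coefficient $a$ for which $P$ is not locally solvable.

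Every disc centred at the origin contains a pair \eqref{bad_pair}. After a small translation in $t$, the segment joining the two points avoids the origin. We can thus choose, one after another, pairwise disjoint open sets $U_k$ shrinking to the origin, with $0\notin\overline{U_k}$, each containing such a segment. By Remark \ref{rem_glue} we may work with a fixed $k$, on which all constants may depend.

\subsection{The rescaled operator}
Write the segment in $U_k$ as $t=\gamma(x)$, $x\in J=[x_1,x_2]$, with $\gamma$ affine. Let $\chi\in\Cc(U_k)$ be real and equal to $1$ on an open neighbourhood $U'$ of the segment. For $0<\eps\le1$ put
\[
a_k=\kappa^2\chi(t,x)\bigl(\eps^2-(t-\gamma(x))^2\bigr).
\]
We fix $\kappa>0$ so small that $\nm{a_k}_{C^k}\le2^{-k}$ for all such $\eps$. On $J$ define
\[
b_*(x)=b(\gamma(x),x),\qquad\omega=1+ib_*/\kappa,\qquad\varphi'=\omega/\kappa.
\]
The derivative $\Im\varphi'=b_*/\kappa^2$ is negative at $x_1$ and positive at $x_2$. We normalise $\varphi$ so that $\min_J\Im\varphi=0$. Then $\Im\varphi>0$ at both endpoints, and $\Im\varphi(x_*)=0$ at some interior point $x_*$.

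Set
\[
z=(t-\gamma(x))/\eps,\qquad E=\exp\bigl(i\varphi(x)/\eps^2-\omega(x)z^2/2\bigr).
\]
In the variables $(z,x)$, conjugation by $E$ turns $\eps\partial_t$ and $\eps^2\partial_x$ into
\[
Z_0=\partial_z-\omega z,\qquad Z=i\omega/\kappa-\eps\gamma'Z_0+\eps^2(\partial_x-\omega'z^2/2).
\]
Hence in $U'$, for $x\in J$, we have $P^*(Ep)=\eps^{-2}E\cL p$, where
\[
\cL p=Z_0^2p-\kappa^2Z\bigl((1-z^2)Zp\bigr)-Z(bp)-\eps Z_0(dp)+\eps^2cp.
\]
Here $b,c,d$ are evaluated at $(\gamma(x)+\eps z,x)$.

Let $\cP$ be the space of polynomials in $z$ with coefficients in $C^\infty(J)$. Taylor expansion in $\eps$ gives a formal series $\cL\sim\sum_j\eps^j\cL_j$ of operators on $\cP$. Since $\omega^2-\omega-i\omega b_*/\kappa=0$,
\[
\cL_0=Z_0^2+\omega^2(1-z^2)-i\omega b_*/\kappa=\partial_z^2-2\omega z\partial_z.
\]
The operator $\cL$ is invariant under $(z,\eps)\mapsto(-z,-\eps)$, so $\cL_1$ reverses parity in $z$. The derivative $\partial_x$ first appears in $\cL_2$. More precisely, $\cL_0$ and $\cL_1$ commute with multiplication by $g\in C^\infty(J)$, while
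\begin{equation}\label{L2}
\cL_2g=g\,\cL_21-\bigl(2i\kappa\omega(1-z^2)+b_*\bigr)g'.
\end{equation}

\subsection{The transport equations}
We solve $\cL p\sim0$ by projecting on the ground state of a harmonic oscillator, a standard device for double characteristics (see \cite{S74}).

\begin{proposition}\label{prop_transport}
For every $N$ there is a finite sum $p=\sum_j\eps^jp_j$, with $p_j\in\cP$ and $p_0(0,x_*)=1$, such that the formal series $\cL p$ is divisible by $\eps^N$.
\end{proposition}

\begin{proof}
Since $\Re\omega=1$, we can define $\Pi:\cP\to C^\infty(J)$ by
\[
\Pi p=\int_\R p\,e^{-\omega z^2}dz\Big/\int_\R e^{-\omega z^2}dz.
\]
From $e^{-\omega z^2}\cL_0p=\partial_z(e^{-\omega z^2}\partial_zp)$ we get $\Pi\cL_0=0$. Also, $\cL_0z^j=-2j\omega z^j+j(j-1)z^{j-2}$, so every element of $\cP$ is the sum of an element of $\cL_0\cP$ and a function of $x$. It follows that $\cL_0\cP=\ker\Pi$.

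The polynomial $\cL_11$ is odd, so there is $e_1\in\cP$ with $\cL_0e_1+\cL_11=0$. As $\Pi z^2=1/(2\omega)$ and $i\kappa\omega=i\kappa-b_*$, formula \eqref{L2} gives
\[
\Pi(g\cL_1e_1+\cL_2g)=-i\kappa\omega g'+g\,\Pi(\cL_1e_1+\cL_21).
\]
The coefficient of $g'$ does not vanish on $J$. Given $R\in\cP$, we can therefore find $g\in C^\infty(J)$ with $g(x_*)=1$ for which this expression equals $\Pi R$. We can then find $e_2\in\cP$ with $\cL_0e_2=R-g\cL_1e_1-\cL_2g$. The sum $p_R=g+\eps ge_1+\eps^2e_2$ satisfies
\[
\cL p_R=\eps^2R+O(\eps^3)
\]
as a formal series.

Start with $p=p_R$ for $R=0$. If $\cL p=\eps^{j+2}R+O(\eps^{j+3})$ with $j\ge1$, replace $p$ by $p-\eps^jp_R$. Finitely many steps give the result.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{theo_iff}
Let $b,c,d$ be real and smooth. The operator \eqref{op_P} is locally solvable at the origin for every real smooth $a$ if and only if $b$ satisfies $(\Psi)$.
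\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{theo_main} with $b_0=b$. For necessity, take $p$ from Proposition \ref{prop_transport} with $N=4k+7$. Let $\eta\in\Cc(U'\cap\{x_1<x<x_2\})$ equal $1$ near the compact set $\{(\gamma(x),x):\Im\varphi(x)=0\}$, and put $v=\eta Ep$. We have
\[
|E|=e^{-\Im\varphi/\eps^2}e^{-z^2/2}=\exp\Bigl(-\eps^{-2}\bigl(\Im\varphi(x)+\tfrac12(t-\gamma(x))^2\bigr)\Bigr).
\]
Thus all terms containing a derivative of $\eta$ are exponentially small as $\eps\to0$.

By Taylor's formula, on the support of $\eta$ every $(z,x)$-derivative of $\cL p$ is bounded by $C\eps^N$ times a power of $1+|z|$. Each derivative in the original variables costs at most a factor $\eps^{-2}$ and a power of $1+|z|$. These powers are absorbed by $e^{-z^2/2}$. Therefore
\[
\nm{P^*v}_{H^k}\le C\eps^{N-2-2k}=C\eps^{2k+5},\qquad\nm{v}_{C^j}\le C_j\eps^{-2j}.
\]
Moreover, $|v(\gamma(x_*),x_*)|\to1$. Lemma \ref{lem_low} with $L=\eps^{-2}$ gives $\nm{v}_{H^{-k}}\ge C^{-1}\eps^{2k+4}$. For small $\eps$ we obtain \eqref{quasi} with $r_k=s_k=k$, and Remark \ref{rem_glue} completes the proof.
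\end{proof}

\begin{remark}
Theorem \ref{theo_iff} concerns solvability for all $a$. For an individual $a$, condition $(\Psi)$ on $b$ is not necessary, as the terms $\sigma a_x+\theta a$ in (H2) show.
\end{remark}

\section{Optimality and examples}\label{sec_ex}
We end with three examples which show that Theorem \ref{theo_model} is sharp among weakly hyperbolic equations. We write $O(\mu^{-\infty})$ for a quantity which decays faster than any power of $\mu$. For a function, the same is required of each derivative.

\subsection{Localisation by oscillating coefficients}
The next lemma is a variant of the construction in \cite{CDS79,CJS87,CS89}.

\begin{lemma}\label{lem_osc}
Let $I$ be a bounded open interval and $0<\delta\le1$. For all large $\mu$ there are real smooth functions $A$ and $w$, with $w$ supported in a fixed compact subset of $I$, such that
\begin{itemize}
\item[(i)] $A\ge1/4$ and $\nm{A-1}_{C^j}\le C_j\mu^{j-1+\delta}$ for all $j$;
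\item[(ii)] $\nm{w}_{C^j}\le C_j\mu^j$ for all $j$, $\sup|w|\ge1$ and $\sup|w'|\ge\mu/2$;
\item[(iii)] $w''+\mu^2Aw=O(\mu^{-\infty})$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eps=\mu^{\delta-1}$, $e(\tau)=\frac\eps4\tanh\tau$ and
\begin{align*}
W(\tau)&=\cos\tau\,\exp\Bigl(-\int_0^\tau e(s)\cos^2s\,ds\Bigr),\\
A_0(\tau)&=1-2e\sin2\tau+e'\cos^2\tau-e^2\cos^4\tau.
\end{align*}
Differentiation gives $W''+A_0W=0$. We have $A_0\ge7/16$ and $\nm{A_0-1}_{C^j}\le C_j\eps$. Since $\int_0^\tau\tanh s\cos^2s\,ds=|\tau|/2+O(1)$, we also have $|W^{(j)}(\tau)|\le C_j\exp(-\eps|\tau|/8)$. Finally, $W(0)=1$ and $W(\pi/2)=0$.

Let $t_0\in I$ and let $\chi_0\in\Cc(I)$ be real and equal to $1$ near $t_0$. Then $A(t)=A_0(\mu(t-t_0))$ and $w(t)=\chi_0(t)W(\mu(t-t_0))$ satisfy (i) and (ii). Property (iii) holds because $\eps\mu=\mu^\delta$.
\end{proof}

In all the examples $x\in\R^n$ and, in the notation of Remark \ref{rem_glue},
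\[
U_k=I\times B,\qquad I=(2^{-k-1},2^{-k}),\qquad B=\{|x|<2^{-k}\}.
\]
Again $k$ is fixed and constants may depend on it. All cut-off functions take values in $[0,1]$ and are independent of the large parameters.

Apply Lemma \ref{lem_osc} on $I$ with $\delta=1$. Put $\alpha=\mu^2\chi A$, where $\chi\in\Cc(I)$ equals $1$ on the support of $w$. Then
\begin{equation}\label{alpha}
\alpha\ge0,\qquad\nm{\alpha}_{C^j}+\nm{\alpha w}_{C^j}\le C_j\mu^{j+2},\qquad w''+\alpha w=O(\mu^{-\infty}).
\end{equation}
We shall take $a_k=\alpha(t)\beta(x)$ and $v_k=v=w(t)y(x)$, with $\beta,y\in\Cc(B)$ and $\beta\ge0$. For $P_0=\partial_t^2-\operatorname{div}_x(a_k\nabla_x)$ we have
\[
P_0^*v=(w''+\alpha w)y-\alpha w\bigl(\operatorname{div}(\beta\nabla y)+y\bigr).
\]
In each example, every $C^j$ norm of $y$ will be bounded by a power of $\mu$. Hence, for $0\le r\le k$,
\begin{equation}\label{product}
\nm{P_0^*v}_{H^r}\le C\mu^{k+2}\nm{\operatorname{div}(\beta\nabla y)+y}_{H^r}+O(\mu^{-\infty}).
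\end{equation}
The same estimate holds for the adjoint of $\partial_t^2-a_k\Delta_x$, with $\Delta(\beta y)$ in place of $\operatorname{div}(\beta\nabla y)$.

\subsection{Example 1: the Sobolev exponents}

\begin{proposition}\label{prop_ex1}
\leavevmode
\begin{itemize}
\item[(i)] There are smooth $a\ge0$ and smooth $f$ such that \eqref{eq_div} has no solution in $\bigcup_{s>-1/2}H^s_{\rm loc}$ in any neighbourhood of the origin.
\item[(ii)] There are smooth $a\ge0$ and $f\in\bigcap_{s<1/2}H^s$ such that \eqref{eq_div} has no distribution solution in any neighbourhood of the origin.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\nu=\mu^{-k-2}$ and $\kappa=\nu^{k(2k+2)}$, and choose
\[
(q_0,q_1,r_k,s_k)=
\begin{cases}
(\nu,\ \kappa,\ \frac12-\frac1{2k},\ k)&\text{for (i)},\\[2pt]
(\kappa,\ \nu,\ k,\ \frac12-\frac1{2k})&\text{for (ii)}.
\end{cases}
\]
Write $B=(-4R,4R)$. Let $\zeta\in\Cc(-2R,2R)$ equal $1$ on $[-R,R]$, and put $q=q_1+(q_0-q_1)\zeta$. Then $\kappa\le q\le\nu$ and $\nm{q}_{C^j}\le C_j\nu$. Let $Y$ be the solution of
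\[
(q^4Y')'+Y=0,\qquad Y=q_0^{-1}e^{ix/q_0^2}\ \text{ on }[-R,R].
\]
The functions $W_0=qY$ and $W_1=q^2W_0'$ satisfy
\[
W_0'=q^{-2}W_1,\qquad W_1'=\bigl(qq''+2(q')^2-q^{-2}\bigr)W_0.
\]
The energy $\mathcal E=|W_0|^2+|W_1|^2$ equals $2$ on $[-R,R]$, and $|\mathcal E'|\le|qq''+2(q')^2|\,\mathcal E$. By Gr\"onwall's lemma, $\mathcal E\le C$ on $B$, uniformly in $\mu$. Using the equation, we see that each derivative of $Y$ is bounded by a power of $\mu$. On each of the two intervals $2R\le|x|<4R$ we have
\[
Y=q_1^{-1}\bigl(c_+e^{ix/q_1^2}+c_-e^{-ix/q_1^2}\bigr),\qquad|c_\pm|\le C.
\]

Take $\eta,\eta_1\in\Cc(B)$ with $\eta=1$ on $[-3R,3R]$ and $\eta_1=1$ near the support of $\eta$. Put $y=\eta Y$ and $\beta=\eta_1q^4$. Then $\nm{\alpha\beta}_{C^k}\le C\mu^{k+2}\nu^4\to0$ as $\mu\to\infty$. Moreover, $(\beta y')'+y=q_1^4(2\eta'Y'+\eta''Y)$, so \eqref{product} gives
\[
\nm{P_0^*v}_{H^{r_k}}\le C\mu^{k+2}q_1^{1-2r_k}+O(\mu^{-\infty}).
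\]

For a lower bound on $v$ we test against $\phi=w(t)\zeta_1(x)e^{ix/q_0^2}$, where $\zeta_1\in\Cc(-R,R)$ is a non-zero cut-off. Lemma \ref{lem_low} gives $\nm{w}_{L^2}^2\ge C^{-1}\mu^{-1}$. Thus $(v,\phi)\ge C^{-1}\mu^{-1}q_0^{-1}$, while $\nm{\phi}_{H^{s_k}}\le C\mu^kq_0^{-2s_k}$. It follows that
\[
\nm{v}_{H^{-s_k}}\ge C^{-1}\mu^{-k-1}q_0^{2s_k-1}.
\]
In both cases $q_1^{1-2r_k}q_0^{1-2s_k}=\kappa^{1/k}\nu^{1-2k}=\nu^3$. Hence
\[
\nm{P_0^*v}_{H^{r_k}}\big/\nm{v}_{H^{-s_k}}\le C\mu^{2k+3}\nu^3+O(\mu^{-\infty})\longrightarrow0.
\]
For large $\mu$ we have \eqref{quasi}, and Remark \ref{rem_glue} gives both assertions.
\end{proof}

\begin{remark}\label{rem_diff}
If $u$ solves \eqref{eq_nondiv} with right-hand side $F$, then $u_x$ solves \eqref{eq_div} with right-hand side $F_x$. Taking for $F$ a primitive in $x$ of the functions $f$ above, we see that the $x$-exponents $3/2$ and $1/2$ in Theorem \ref{theo_model}(ii) are optimal as well.
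\end{remark}

\subsection{Example 2: the regularity of the coefficient}

\begin{proposition}\label{prop_ex2}
There are a smooth $f$ and a coefficient
\[
a\in C^\infty(\R^2\setminus\{0\})\cap\bigcap_{\gamma<1}C^{2,\gamma}(\R^2),\qquad a\ge0,
\]
such that no distribution on a neighbourhood $\Omega$ of the origin solves \eqref{eq_div} in $\Omega\setminus\{0\}$. The same is true for \eqref{eq_nondiv}.
\end{proposition}

\begin{proof}
Let $\delta=1/(k+2)$ and $\ell=\mu^{6/\delta}$. Apply Lemma \ref{lem_osc} on the interval $B$, with this $\delta$ and with $\ell$ in place of $\mu$. Call the resulting functions $A_1(x)$ and $w_1(x)$. Let $\eta\in\Cc(B)$ equal $1$ near the support of $w_1$, and put
\[
\beta=\ell^{-2}\eta/A_1,\qquad y=\ell^{-1}w_1'.
\]
Then
\[
(\beta y')'+y=\ell^{-1}\bigl(\beta(w_1''+\ell^2A_1w_1)\bigr)'=O(\ell^{-\infty}).
\]
By \eqref{product} and Lemma \ref{lem_low} with $L=\ell$, the inequality \eqref{quasi} holds with $r_k=s_k=k$ when $\mu$ is large.

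Lemma \ref{lem_osc}(i) gives $\nm{\beta}_{C^2}\le C\ell^{\delta-1}$ and $\nm{\beta}_{C^3}\le C\ell^\delta$. By interpolation, $\nm{\beta}_{C^{2,1-2\delta}}\le C\ell^{-\delta}$. Together with \eqref{alpha} this yields
\[
\nm{a_k}_{C^{2,1-2\delta}}\le C\mu^5\ell^{-\delta}=C\mu^{-1}\le2^{-k}
\]
for large $\mu$. Since $1-2\delta\to1$ as $k\to\infty$, the series $a=\sum_ka_k$ converges in every $C^{2,\gamma}$ with $\gamma<1$. It is locally finite away from the origin. Proposition \ref{prop_non} proves the assertion for \eqref{eq_div}, and \eqref{eq_nondiv} is treated as in Remark \ref{rem_diff}.
\end{proof}

\subsection{Example 3: higher space dimension}
When $n\ge2$, a smooth speed can trap waves in $x$ along a stable closed ray, as in the quasimode construction of \cite{R76}. We combine this with the localisation in $t$ given by \eqref{alpha}.

\begin{proposition}\label{prop_ex3}
Let $n\ge2$. For each of the operators
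\[
\partial_t^2-\operatorname{div}_x(a\nabla_x),\qquad\partial_t^2-a\Delta_x,
\]
there is $a\in C^\infty(\R^{1+n})$, $a\ge0$, for which it is not locally solvable at the origin.
\end{proposition}

\begin{proof}
Let $\ell$ be a large integer and $\mu=\ell^{1/(k+2)}$. Write $r=|x|$ and $R=2^{-k-1}$. On the shell $\Sigma=\{|r-R|\le R/2\}\subset B$ consider
\[
Y=e^{-\ell(r-R)^2/2}\Bigl(\frac{x_1+ix_2}{r}\Bigr)^\ell.
\]
The second factor is a spherical harmonic of degree $\ell$. Therefore $\Delta Y=-GY$, with
\[
G(r)=\frac{\ell(\ell+n-2)}{r^2}-\ell^2(r-R)^2+\ell+(n-1)\ell\,\frac{r-R}{r}.
\]
As $\ell\to\infty$, the function $\ell^{-2}G$ converges in $C^\infty(\Sigma)$ to $r^{-2}-(r-R)^2>0$. Let $\eta,\eta_1$ be cut-offs supported in the interior of $\Sigma$, with $\eta=1$ near $r=R$ and $\eta_1=1$ near the support of $\eta$. On the support of $\nabla\eta$ we have $Y=O(\ell^{-\infty})$. Put $N=2k+n+3$.

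For the operator in divergence form, let
\[
T=-\ell(r-R)G^{-1}\partial_r,\qquad\beta_0=\sum_{j=0}^{N-1}T^j(G^{-1}).
\]
We have $T^j(G^{-1})=O(\ell^{-2-j})$ in $C^\infty(\Sigma)$. In particular, $\ell^2\beta_0$ converges in $C^\infty(\Sigma)$ to a positive function. Furthermore,
\[
\operatorname{div}(\beta_0\nabla Y)+Y=G\,(G^{-1}-\beta_0+T\beta_0)\,Y=G\,T^N(G^{-1})\,Y.
\]
With $\beta=\eta_1\beta_0$ and $y=\eta Y$ we get $\nm{\operatorname{div}(\beta\nabla y)+y}_{H^k}\le C\ell^{k-N}$.

For the operator in non-divergence form, take $\beta=\eta_1G^{-1}$ and $y=\ell^{-2}\eta GY$. Then $\Delta(\beta y)+y=\ell^{-2}[\Delta,\eta]Y=O(\ell^{-\infty})$.

In both cases $\beta\ge0$ for large $\ell$, and $\nm{\alpha\beta}_{C^k}\le C\mu^{k+2}\ell^{-2}=C\ell^{-1}$. Denote the corresponding operator by $P$. From \eqref{product} and Lemma \ref{lem_low} with $L=\ell$ we obtain
\[
\nm{P^*v}_{H^k}\le C\ell^{k+1-N}=C\ell^{-k-n-2},\qquad\nm{v}_{H^{-k}}\ge C^{-1}\ell^{-k-n-1}.
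\]
Thus \eqref{quasi} holds with $r_k=s_k=k$ for large $\ell$, and Remark \ref{rem_glue} applies.
\end{proof}

By Theorem \ref{theo_model} and Proposition \ref{prop_ex3}, the wave equation $\partial_t^2u-a(t,x)\Delta_xu=f$ is locally solvable for every smooth $a\ge0$ if and only if the space dimension is one.

\begin{thebibliography}{CNOP11}

\bibitem[BF73]{BF73}
R. Beals and C. Fefferman.
On local solvability of linear partial differential equations.
{\em Ann. of Math.}, 97:482--498, 1973.

\bibitem[BF76]{BF76}
R. Beals and C. Fefferman.
On hypoellipticity of second order operators.
{\em Comm. Partial Differential Equations}, 1:73--85, 1976.

\bibitem[CCP10]{CCP10}
F. Colombini, P. D. Cordaro and L. Pernazza.
Local solvability for a class of evolution equations.
{\em J. Funct. Anal.}, 258:3469--3491, 2010.

\bibitem[CDS79]{CDS79}
F. Colombini, E. De Giorgi and S. Spagnolo.
Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps.
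{\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 6:511--559, 1979.

\bibitem[CJS87]{CJS87}
F. Colombini, E. Jannelli and S. Spagnolo.
Nonuniqueness in hyperbolic Cauchy problems.
{\em Ann. of Math.}, 126:495--524, 1987.

\bibitem[CNOP11]{CNOP11}
F. Colombini, T. Nishitani, N. Orr\`u and L. Pernazza.
Some well-posed Cauchy problem for second order hyperbolic equations with two independent variables.
{\em Osaka J. Math.}, 48:645--673, 2011.

\bibitem[CS82]{CS82}
F. Colombini and S. Spagnolo.
An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$.
{\em Acta Math.}, 148:243--253, 1982.

\bibitem[CS89]{CS89}
F. Colombini and S. Spagnolo.
Some examples of hyperbolic equations without local solvability.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 22:109--125, 1989.

\bibitem[D06]{D06}
N. Dencker.
The resolution of the Nirenberg--Treves conjecture.
{\em Ann. of Math.}, 163:405--444, 2006.

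\bibitem[D24]{D24}
N. Dencker.
Sufficient conditions for solvability of operators of subprincipal type.
arXiv:2403.19054, 2024.

\bibitem[E96]{E96}
Yu. V. Egorov.
On a linear hyperbolic equation with smooth coefficients without solutions.
{\em Banach Center Publ.}, 33:61--66, 1996.

\bibitem[FP16]{FP16}
S. Federico and A. Parmeggiani.
Local solvability of a class of degenerate second order operators.
{\em Comm. Partial Differential Equations}, 41:484--514, 2016.

\bibitem[FP18]{FP18}
S. Federico and A. Parmeggiani.
On the local solvability of a class of degenerate second order operators with complex coefficients.
arXiv:1807.01040, 2018.

\bibitem[F58]{F58}
K. O. Friedrichs.
Symmetric positive linear differential equations.
{\em Comm. Pure Appl. Math.}, 11:333--418, 1958.

\bibitem[G21]{G21}
C. Garetto.
On the wave equation with multiplicities and space-dependent irregular coefficients.
{\em Trans. Amer. Math. Soc.}, 374:3131--3176, 2021.

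\bibitem[HK10]{HK10}
Q. Han and M. Khuri.
On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign.
{\em Comm. Anal. Geom.}, 18:649--704, 2010.

\bibitem[H63]{H63}
L. H\"ormander.
{\em Linear Partial Differential Operators}.
Springer, Berlin, 1963.

\bibitem[H85]{H85}
L. H\"ormander.
{\em The Analysis of Linear Partial Differential Operators III}.
Springer, Berlin, 1985.

\bibitem[Ka71]{Ka71}
Y. Kannai.
An unsolvable hypoelliptic differential operator.
{\em Israel J. Math.}, 9:306--315, 1971.

\bibitem[Kh11]{Kh11}
M. A. Khuri.
Boundary value problems for mixed type equations and applications.
arXiv:1106.4000, 2011.

\bibitem[Le88]{Le88}
N. Lerner.
Sufficiency of condition $(\psi)$ for local solvability in two dimensions.
{\em Ann. of Math.}, 128:243--258, 1988.

\bibitem[Li86]{Li86}
C.-S. Lin.
The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly.
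{\em Comm. Pure Appl. Math.}, 39:867--887, 1986.

\bibitem[M58]{M58}
C. S. Morawetz.
A weak solution for a system of equations of elliptic-hyperbolic type.
{\em Comm. Pure Appl. Math.}, 11:315--331, 1958.

\bibitem[NT70]{NT70}
L. Nirenberg and F. Treves.
On local solvability of linear partial differential equations, I and II.
{\em Comm. Pure Appl. Math.}, 23:1--38 and 459--509, 1970.

\bibitem[N80]{N80}
T. Nishitani.
The Cauchy problem for weakly hyperbolic equations of second order.
{\em Comm. Partial Differential Equations}, 5:1273--1296, 1980.

\bibitem[O70]{O70}
O. A. Oleinik.
On the Cauchy problem for weakly hyperbolic equations.
{\em Comm. Pure Appl. Math.}, 23:569--586, 1970.

\bibitem[R76]{R76}
J. V. Ralston.
On the construction of quasimodes associated with stable periodic orbits.
{\em Comm. Math. Phys.}, 51:219--242, 1976.

\bibitem[S74]{S74}
J. Sj\"ostrand.
Parametrices for pseudodifferential operators with multiple characteristics.
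{\em Ark. Mat.}, 12:85--130, 1974.

\end{thebibliography}
\end{document}
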